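# Prime-free translates and Ruzsa's conjecture on almost complements of the primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if almost every positive integer is the sum of a prime and an element of $\mathcal B$, then $|\mathcal B\cap[0,x]|/\log x\to\infty$. Ruzsa conjectured this in 1998, and a construction of his shows that it is best possible. It follows from a general theorem: for an arbitrary set $A\subset[-x^2,x^2]$ of $O(\log x)$ integers, a positive proportion of the translates $n+A$ with $n\le x$ contain no prime. The same weights give two further results. For all $\lambda>0$ and $m\ge0$, a positive proportion of the intervals $(n,n+\lambda\log n]$ contain exactly $m$ primes. Chains of any fixed number of consecutive large prime gaps have positive lower density.

## 1. Introduction

### Ruzsa's conjecture

Let $\mathbb P$ be the set of primes. For $\mathcal B\subset\mathbb Z_{\ge0}$ put
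$$B(x)=|\mathcal B\cap[0,x]|,\qquad E(x)=\#\{1\le n\le x:\ n\notin\mathbb P+\mathcal B\}.$$
Erdős [E2] constructed a set with $E(x)=O(1)$ and $B(x)\ll\log^2x$. Ruzsa [Ru] showed that, for every function $\omega(x)\to\infty$, some set has $E(x)=o(x)$ and $B(x)\ll\omega(x)\log x$. He conjectured that the factor $\omega(x)$ is necessary.

**Conjecture** [Ru, Conjecture 1]. *If $\mathbb P+\mathcal B$ has density one, then $B(x)/\log x\to\infty$.*

Counting gives only $\liminf B(x)/\log x\ge1$. When $E(x)=O(1)$, Ruzsa improved the constant to $e^\gamma$. Radomskii [Ra] recently proved $B(x)\gg\log x\log\log x$ in that case, which settles Ruzsa's weaker Conjecture 2. He notes that his argument does not establish Conjecture 1. We prove it.

**Theorem 1.** *There are absolute constants $c,C,x_0>0$ such that, if $x\ge x_0$, $1\le\lambda\le c\log\log x$ and $B(x)\le\lambda\log x$, then*
$$E(x)\ge x\exp(-e^{C\lambda}).$$
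*In particular, Ruzsa's conjecture is true. Moreover, if $\theta>0$ and $E(x)\le x\exp(-(\log x)^\theta)$ for all large $x$, then $B(x)\gg_\theta\log x\log\log x$.*

Thus Radomskii's bound persists when $x^{1-o(1)}$ exceptions of this size are allowed. Theorem 1 is a special case of the following.

**Theorem 2.** *There are absolute constants $c,C,x_0>0$ with the following property. Let $x\ge x_0$, $1\le q\le x$ and $1\le\lambda\le c\log\log x$. Let $A\subset[-x^2,x^2]$ be a set of at most $\lambda\frac{\varphi(q)}q\log x$ integers. Then*
$$\#\{1\le n\le x:\ (n,q)=1,\ (n+A)\cap\mathbb P=\emptyset\}\ge\frac{\varphi(q)}q\,x\exp(-e^{C\lambda}).$$

For general $A$ and $q=1$, the existence of a prime-free translate is due to Radomskii [Ra]. For an interval $A$, with $q=1$ and $\lambda$ fixed, a positive proportion was obtained by OpenAI [O2].

### Further results

Let $p(q,a)$ be the least prime congruent to $a$ modulo $q$. Shatunov [Sh] proved that, for every large $q$, some reduced class has $p(q,a)\gg\varphi(q)\log q\log\log q$. Erdős [E1] showed, for some $\delta>0$ and infinitely many $q$, that a positive proportion of the classes have $p(q,a)>(1+\delta)\varphi(q)\log q$. We obtain a positive proportion for every constant and every large modulus.

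**Corollary 3.** *For all large $q$ and $1\le\lambda\le\frac c2\log\log q$, at least $\varphi(q)\exp(-e^{2C\lambda})$ reduced classes $a \bmod q$ satisfy $p(q,a)>\lambda\varphi(q)\log q$.*

Gallagher [Ga] showed, assuming a uniform Hardy–Littlewood conjecture, that the number of primes in $(n,n+\lambda\log n]$ is Poisson distributed. Unconditionally, Freiberg [Fr] showed that each value $m$ is taken for at least $x^{1-o(1)}$ integers $n\le x$. Mastrostefano [Mas] obtained a positive proportion when $\lambda$ is small in terms of $m$; see also Sono [So]. For $m=0$ a positive proportion follows from [O2]. We remove these restrictions.

**Theorem 4.** *For every $\lambda>0$ and every integer $m\ge0$, the set of $n$ with $\pi(n+\lambda\log n)-\pi(n)=m$ has positive lower density.*

Let $p_n$ be the $n$th prime. Maier [Mai] and Ford, Maynard and Tao [FMT] found infinitely many chains of $k$ consecutive large gaps. The main theorem of [O2] gives positive lower density for $k=1$. We obtain it for every $k$.

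**Theorem 5.** *For every $\lambda>0$ and $k\ge1$, the set of $n$ such that $p_{n+i}-p_{n+i-1}>\lambda\log p_n$ for all $1\le i\le k$ has positive lower density.*

We do not expect the double exponential in Theorem 1 to be optimal. Erdős's question whether $E(x)=O(1)$ is compatible with $B(x)=o(\log^2x)$ is not settled here.

### Method and credit

The key idea is that of Goldston and Yıldırım [GY, (2.14) and §7]. One weights $n$ by the square of a linear combination of products of short divisor sums, taken over tuples of shifts of different lengths. A fourth moment then turns a weighted inequality into a positive proportion.

Goldston and Yıldırım choose the combination so as to favour primes. Its use to suppress primes is due to [O1, O2]. We take the coefficients proportional to $-1/\log r$, and the product cut-off, from [O1] as adapted in [Ra]. Discarding the primes that divide differences of shifts is also from [Ra].

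The obstacle for an arbitrary set $A$ is the fourth moment. For intervals it is computed by averaging singular series, and no such average is available in general. We insert into each divisor sum the indicator that $n+a$ survives a sieve up to $x^{1/u^4}$, and we use only moduli above the much larger threshold $x^{1/u^2}$. The weight then has degree $O(u^2)$ in these indicators. Taking absolute values costs $\exp(O(u^2\log u))$, whatever $A$ and $x$ are, while the fundamental lemma of the sieve saves $\exp(-u^4/20)$. This permits comparison with a simple probability model. In that model the weights of disjoint sets are negatively correlated, which leads to Theorem 4.

### Quoted results

Theorems 1 and 2 use only Mertens' estimates and the following.

**(F) Fundamental lemma** [FI, Lemma 6.8 and Theorem 6.9]. Let $\mathcal Q$ be a set of primes below $z$. Let $g$ be multiplicative, with $0\le g(p)<1$ on $\mathcal Q$ and, for some $\kappa\ge0$ and $K_0>1$,
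$$\prod_{p\in\mathcal Q,\ t\le p<t'}(1-g(p))^{-1}\le K_0\Big(\frac{\log t'}{\log t}\Big)^\kappa\qquad(2\le t<t').$$
Suppose a finite family of integers with nonnegative weights gives mass $\mathcal Xg(d)+\varepsilon_d$ to the multiples of $d$, for each squarefree $d$ composed of primes of $\mathcal Q$. If $s\ge9\kappa+1$, the mass of the integers with no prime factor in $\mathcal Q$ is
$$\mathcal X\prod_{p\in\mathcal Q}(1-g(p))\,\big(1+O(e^{9\kappa-s}K_0^{10})\big)+O\Big(\sum_{d\le z^s}|\varepsilon_d|\Big),$$
with absolute implied constants.

The additional inputs for Theorems 4 and 5 are stated in §§6–7.

## 2. Set-up

Throughout, $x$ is large and $L=\log x$. Implied constants are absolute unless otherwise indicated. We fix:

- an integer $1\le q\le x$ and a prime $p_*\le x$ (outside §7, take $p_*=2$);
- a set $\mathcal H\subset[-x^2,x^2]$ of at most $L^2$ integers;
- a real number $u$ with $u_0\le u\le L^{1/20}$, where $u_0$ is a sufficiently large absolute constant.

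Put
$$z=x^{1/u^4},\qquad U=x^{1/u^2},\qquad R=x^{1/u},\qquad D=x^{1/100}.$$
Then $\log z\ge L^{4/5}$ and $L^6<z<U<R<D$.

**Very small primes.** Let $W$ be the product of the primes $p\le L^{1/3}$ not dividing $qp_*$. Then $W\le4^{L^{1/3}}$. For $b\bmod W$ let
$$\mathcal N_b=\{1\le n\le x:\ (n,q)=1,\ n\equiv b \bmod W\},$$
and let $\langle\cdot\rangle_b$ denote the average over $\mathcal N_b$.

If $(d,qW)=1$, Möbius inversion shows that each class modulo $d$ contains $x\varphi(q)/(qWd)+O(\tau(q))$ elements of $\mathcal N_b$. Here $\tau(q)=x^{o(1)}$ is the number of divisors of $q$. Hence
$$|\mathcal N_b|\sim\frac{x\varphi(q)}{qW},\qquad \langle\mathbf 1_{n\equiv a\bmod d}\rangle_b=\frac1d+O(x^{-1/2}).\tag{1}$$

For $A\subset\mathcal H$ put $A_b=\{a\in A:(a+b,W)=1\}$. Since
$$\frac{\varphi(q)}q\frac{\varphi(W)}W\le2\prod_{p\le L^{1/3}}\Big(1-\frac1p\Big)\le\frac6{\log L},$$
we have
$$\frac1W\sum_{b\bmod W}|A_b|=|A|\frac{\varphi(W)}W\le\frac{6|A|}{\log L}\cdot\frac q{\varphi(q)}.\tag{2}$$

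**Good primes.** Call a prime $p>L^6$ *good* if it does not divide $qp_*\prod(a'-a)$, where the product is over pairs $a<a'$ in $\mathcal H$. The logarithm of this integer is at most $2L^5$. So the primes above $L^6$ that are not good have reciprocal sum at most $1/L$.

Let $\mathcal P_0$ be the set of good primes below $z$, and $\mathcal P_1$ the set of good primes in $[z,D]$. By Mertens' theorem,
$$V:=\prod_{p\in\mathcal P_0}\Big(1-\frac1p\Big)\ll\frac{\log L}{\log z},\qquad H:=\prod_{p\in\mathcal P_1}\Big(1-\frac1p\Big)^{-1}\ll u^4.\tag{3}$$

**Coefficients.** The letter $r$, with or without a subscript, always denotes a squarefree product of primes of $\mathcal P_1$, possibly $1$. Put
$$G(t)=\sum_{r\le t}\frac1{\varphi(r)},\qquad\beta=\sum_{U<r\le R}\frac1{\varphi(r)\log r}.$$

**Lemma 6.** *We have $G(t)\asymp\log t/\log z$ for $z\le t\le D$, and $\beta\asymp\log u/\log z$.*

*Proof.* The upper bound follows from $G(t)\le\prod_{z\le p\le t}(1-1/p)^{-1}$.

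For the lower bound, factor each $n\le t$ into its $\mathcal P_1$-part and the rest. The integers with radical $r$ have reciprocal sum $1/\varphi(r)$, so
$$\log t\le\sum_{n\le t}\frac1n\le G(t)\prod_{p\le t,\ p\notin\mathcal P_1}\Big(1-\frac1p\Big)^{-1}\ll G(t)\log z.$$

Partial summation gives
$$\beta=\int_U^R\frac{G(t)\,dt}{t\log^2t}+O\Big(\frac1{\log z}\Big).$$
The integral is $\asymp\log u/\log z$, because $\log R/\log U=u$. It dominates the error term since $u\ge u_0$. ∎

Define $y(1)=1$, $y(r)=-1/(\beta\log r)$ for $U<r\le R$, and $y(r)=0$ otherwise. Since $\beta\log U\ge1$, we have $|y(r)|\le1$ and
$$\sum_r\frac{y(r)}{\varphi(r)}=0,\qquad\sum_r\frac{y(r)^2\log r}{\varphi(r)}=\frac1\beta,\qquad\sigma:=\sum_r\frac{y(r)^2}{\varphi(r)}\in[1,2].\tag{4}$$

Put $K=\frac14\beta\log D$. Then $K\asymp u^4\log u$, so $u^4\le K\le u^5$. Call a set $A\subset\mathcal H$ *small* if
$$|A|\le c_1\frac{L\log u}{\log L}.$$
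By (3), we may fix the absolute constant $c_1>0$ so that every small set satisfies
$$|A|V\le K/20.\tag{5}$$

## 3. Comparison with a probability model

For $a\in\mathcal H$ and $p\in\mathcal P_1$, consider the following functions of an integer $n$:
$$I_a=\mathbf 1(n+a\text{ has no prime factor in }\mathcal P_0),\qquad X_{p,a}=\mathbf 1(p\mid n+a).$$
We also regard them as formal $\{0,1\}$-valued variables. Polynomials in these variables are always reduced to multilinear form, using only $I_a^2=I_a$ and $X_{p,a}^2=X_{p,a}$.

In the *model*, the vector $I=(I_a)$ is obtained by choosing $n$ uniformly modulo $\prod_{p\in\mathcal P_0}p$. The variables $X_{p,a}$ are independent of each other and of $I$, with $\mathbf P(X_{p,a}=1)=1/p$. We write $\mathbf E$ for expectation in the model.

The elements of $\mathcal H$ are distinct modulo each good prime. So for $J\subset\mathcal H$ with $|J|=j$,
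$$\mathbf E\prod_{a\in J}I_a=v_j:=\prod_{p\in\mathcal P_0}\Big(1-\frac jp\Big),\qquad v_{i+j}\le v_iv_j,\qquad v_j\le V^j.\tag{6}$$

For a polynomial $F$ we use the following notation.

- $F^*$ is obtained by replacing each coefficient by its absolute value.
- $\|F\|$ is the sum of the coefficients of $F^*$.
- $\deg F$ is the largest number of variables $I_a$ in a monomial.

We have $(F_1F_2)^*\le F_1^*F_2^*$ and $(F_1+F_2)^*\le F_1^*+F_2^*$ coefficientwise, and hence pointwise. Also $\|F_1F_2\|\le\|F_1\|\|F_2\|$. Call $F$ *tame* if
$$\deg F\le4u^2,\qquad\|F\|\le x^{1/5},\qquad\mathbf E(F^*)^2\le e^{u^3}.$$

**Lemma 7.** *If $F$ is tame, then $|\langle F\rangle_b-\mathbf EF|\le e^{-u}$ for every $b$.*

*Proof.* Say that a monomial *collides* if it contains $X_{p,a}X_{p,a'}$ for some $p$ and some $a\ne a'$. Such a monomial vanishes on the integers, because $p$ is good.

In the model, a colliding monomial vanishes outside the event $\mathcal C$ that $X_{p,a}=X_{p,a'}=1$ for some $p$ and some $a\ne a'$. We have $\mathbf P(\mathcal C)\le L^4\sum_{p\ge z}p^{-2}\ll L^4/z$. By Cauchy–Schwarz, the colliding monomials contribute to $\mathbf EF$ at most
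$$\mathbf E(F^*\mathbf 1_{\mathcal C})\ll e^{u^3}L^2z^{-1/2}\tag{7}$$
in absolute value.

Now let $\mathfrak m$ be a non-colliding monomial with $I$-part $\prod_{a\in J}I_a$, where $j=|J|\le4u^2$. Its $X$-part is the indicator of one class modulo $d_1$, the product of the primes that occur in it. Thus $\mathbf E\mathfrak m=v_j/d_1$.

Let $d_0$ be a squarefree product of primes of $\mathcal P_0$. The condition $d_0\mid\prod_{a\in J}(n+a)$ defines $j^{\omega(d_0)}\le d_0$ classes modulo $d_0$, where $\omega$ counts prime factors. By (1) we may apply (F) with
$$\mathcal X=1/d_1,\qquad g(p)=j/p,\qquad\varepsilon_{d_0}\ll d_0x^{-1/2}.$$
Since $(1-j/p)^{-1}\le e^{2j/p}$, we can take $\kappa=8u^2$ and $K_0=e^{O(u^2)}$. Choose $s=u^4/10$, so that $z^s=x^{1/10}$. This gives
$$\langle\mathfrak m\rangle_b=\big(1+O(e^{-u^4/20})\big)\mathbf E\mathfrak m+O(x^{-3/10}).$$

Summing over all monomials, we obtain
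$$\langle F\rangle_b-\mathbf EF\ll e^{u^3-u^4/20}+x^{-1/10}+e^{u^3}L^2z^{-1/2}.$$
The lemma follows, because $u_0\le u\le L^{1/20}$ and $\log z\ge L^{4/5}$. ∎

## 4. The weights

Put
$$\xi_{r,a}=\prod_{p\mid r}\frac{1-pX_{p,a}}{p-1}.$$
On the integers this is a short divisor sum, equal to $1/\varphi(r)$ when $(n+a,r)=1$. In the model, $\xi_{p,a}$ has mean $0$ and variance $1/(p-1)$. Hence the products $\prod_a\xi_{r_a,a}$ belonging to distinct tuples $(r_a)$ are orthogonal, with mean squares $\prod_a1/\varphi(r_a)$.

For a small set $A$ define
$$\Psi_A=\sum_{\substack{(r_a)_{a\in A}\\ \prod r_a\le D}}\ \prod_{a:\ r_a>1}I_a\,y(r_a)\,\xi_{r_a,a},\qquad N_A=\mathbf E\Psi_A^2,\qquad w_A=\frac{\Psi_A^2}{N_A}.$$
The tuple $(1,\dots,1)$ contributes $1$ to $\Psi_A$, so $N_A\ge1$ by orthogonality.

Let $\mathcal R_A$ be the set of integers $n$ such that some element of $n+A$ has no prime factor $\le R$.

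**Proposition 8.** *Let $A$ and $A'$ be disjoint small sets. For every $b\bmod W$:*

1. $|\langle w_A\rangle_b-1|\le e^{-u}$;
2. $\langle w_A^2\rangle_b\le e^{u^3}$;
3. $\langle w_Aw_{A'}\rangle_b\le1+e^{-u}$;
4. $\langle w_A\mathbf 1_{\mathcal R_A}\rangle_b\le1/u$.

*Proof.* **Step 1: size estimates.** In a nonzero term of $\Psi_A$, every $r_a>1$ exceeds $U$. Hence at most $u^2$ of the $r_a$ exceed $1$.

Suppose that $v=\prod r_a$ has $t$ prime factors, counted with multiplicity. The corresponding term has norm at most $2^t$, and at most $|A|^t$ tuples have product $v$. Since $(2|A|)^t\le z^t\le v$, we get
$$\deg\Psi_A\le u^2,\qquad\|\Psi_A\|\le D^2.\tag{8}$$

Define
$$M_a=\sum_r\xi_{r,a}^*=H\prod_{p\in\mathcal P_1}(1+X_{p,a}),\qquad\Gamma_A=\sum_{\substack{J\subset A\\|J|\le u^2}}\ \prod_{a\in J}I_aM_a^2.$$
Then $M_a\ge1$, and pointwise
$$\Gamma_A\ge1,\qquad\Psi_A^*\le\Gamma_A,\qquad\sum_{a\in A}I_aM_a^2\le\Gamma_A.\tag{9}$$
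The $M_a$ are independent of each other and of $I$. By (3),
$$\mathbf EM_a^{16}=H^{16}\prod_{p\in\mathcal P_1}\Big(1+\frac{2^{16}-1}p\Big)\le H^{16+2^{16}}\le u^{O(1)}.$$

Expand $\Gamma_A^8$, and group the tuples $(J_1,\dots,J_8)$ by their union, which has size $j\le8u^2$. There are at most $|A|^j$ such unions, and each arises from at most $2^{8j}$ tuples. By (5) and (6),
$$\mathbf E\Gamma_A^8\le\sum_{j\le8u^2}\big(2^8|A|Vu^{O(1)}\big)^j\le\exp\big(O(u^2\log u)\big)\le e^{u^3}.\tag{10}$$

By (8)–(10) and Cauchy–Schwarz, the polynomials $w_A$, $w_A^2$ and $w_Aw_{A'}$ are tame. We have $\mathbf Ew_A=1$ and $\mathbf Ew_A^2\le\mathbf E\Gamma_A^4\le e^{u^3/2}$. Lemma 7 now gives parts 1 and 2.

**Step 2: negative correlation.** By orthogonality,
$$\mathbf E(\Psi_A^2\mid I)=\sum_{\prod r_a\le D}\ \prod_{a:\ r_a>1}I_a\frac{y(r_a)^2}{\varphi(r_a)}.\tag{11}$$
This is a polynomial in $(I_a)_{a\in A}$ with nonnegative coefficients. Given $I$, the variables $\Psi_A$ and $\Psi_{A'}$ are independent. The inequality $v_{i+j}\le v_iv_j$ therefore gives $\mathbf E\Psi_A^2\Psi_{A'}^2\le N_AN_{A'}$. Lemma 7 gives part 3.

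**Step 3: a majorant on $\mathcal R_A$.** For $a\in A$, let $\Psi_{A,a}$ be obtained from $I_a\Psi_A$ by setting $X_{p,a}=0$ for all $p$. Put
$$\Phi=\sum_{a\in A}\Psi_{A,a}^2.$$
Only primes $p\le R$ occur in $\Psi_A$. So if $n+a$ has no prime factor $\le R$, then $\Psi_A(n)=\Psi_{A,a}(n)$. Hence $\Psi_A^2\mathbf 1_{\mathcal R_A}\le\Phi$ on the integers.

Setting variables to zero only deletes monomials, so $\Psi_{A,a}^*\le I_a\Psi_A^*$ coefficientwise. It follows that $\Phi^*\le\Gamma_A^3$, $\|\Phi\|\le L^2D^4$ and $\deg\Phi\le2u^2+1$. Thus $\Phi/N_A$ is tame. By Lemma 7, part 4 will follow from
$$\mathbf E\Phi\le\frac{N_A}{2u}.\tag{12}$$

**Step 4: proof of (12).** Summing first over $r_a$, we find
$$\Psi_{A,a}=I_a\sum_{\substack{(r_{a'})_{a'\ne a}\\ v=\prod r_{a'}\le D}}\vartheta(v)\prod_{a':\ r_{a'}>1}I_{a'}y(r_{a'})\xi_{r_{a'},a'},\qquad\vartheta(v)=\sum_{r\le D/v}\frac{y(r)}{\varphi(r)}.$$
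By (4) and the signs of the $y(r)$, we have $0\le\vartheta(v)\le1$, and $\vartheta(v)=0$ when $v\le D/R$.

Let $\rho_1,\rho_2,\dots$ be independent random integers with $\mathbf P(\rho_i=r)=y(r)^2/(\sigma\varphi(r))$. Put
$$\delta_j=\mathbf P(\rho_1\cdots\rho_j>D/R),\qquad S=\sum_{a\in A}I_a.$$
The sequence $\delta_j$ is nondecreasing. Orthogonality and (11) give
$$\mathbf E(\Psi_A^2\mid I)\ge\sigma^S(1-\delta_S),\qquad\mathbf E(\Phi\mid I)\le S\sigma^S\delta_S.\tag{13}$$

Since $\rho_i\le R$, and $e^t\le1+2t$ on $[0,1]$, (4) gives
$$\mathbf E\,\rho_i^{1/\log R}\le1+\frac2{\beta\log R}.$$
For $j\le K=\frac14\beta\log D$, Markov's inequality now yields
$$\delta_j\le\exp\Big(1-\frac{\log D}{\log R}+\frac{2j}{\beta\log R}\Big)\le e^{1-u/200}\le\frac12.$$
By (13), the event $S\le K$ therefore contributes at most $2Ke^{1-u/200}N_A$ to $\mathbf E\Phi$.

If $S>K$, then $S\sigma^S\le4^S\le2^{-K}8^S$. By (5) and (6),
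$$\mathbf E8^S=\mathbf E\prod_{a\in A}(1+7I_a)\le(1+7V)^{|A|}\le e^{7K/20}.$$
So the event $S>K$ contributes at most $2^{-K}e^{7K/20}\le e^{-K/3}$.

As $u^4\le K\le u^5$ and $N_A\ge1$, these two bounds give (12). ∎

## 5. Proofs of Theorems 1 and 2 and Corollary 3

**Proof of Theorem 2.** Put
$$C_1=\max(12/c_1,\ \log u_0),\qquad c=\frac1{20C_1},\qquad C=4C_1.$$
Take $\mathcal H=A$ and $u=e^{C_1\lambda}$. Then $|\mathcal H|\le L^2$ and $u_0\le u\le L^{1/20}$.

By (2), at least half of the classes $b\bmod W$ satisfy $|A_b|\le12\lambda L/\log L$. For each such $b$ the set $A_b$ is small. Put $\mathcal G_b=\mathcal N_b\setminus\mathcal R_{A_b}$. By parts 1, 4 and 2 of Proposition 8,
$$\frac12\le\langle w_{A_b}\mathbf 1_{\mathcal G_b}\rangle_b\le\big(e^{u^3}\langle\mathbf 1_{\mathcal G_b}\rangle_b\big)^{1/2}.$$

Let $n\in\mathcal G_b$. If $a\in A_b$, then $n+a$ has a prime factor $\le R$ by the definition of $\mathcal G_b$. If $a\in A\setminus A_b$, then $n+a$ has a prime factor dividing $W$.

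By (1), there are therefore at least $\frac1{16}\frac{\varphi(q)}qxe^{-u^3}=x^{1-o(1)}$ integers $n\le x$, coprime to $q$, for which every element of $n+A$ has a prime factor $\le R$. For at most $|A|R\le x^{1/2}$ of them, some element of $n+A$ is itself a prime $\le R$. At least $\frac{\varphi(q)}qxe^{-u^4}$ integers remain, and $u^4=e^{C\lambda}$. ∎

**Proof of Theorem 1.** Apply Theorem 2 with $q=1$ and $A=-(\mathcal B\cap[0,x])$. If $n\le x$ and $n+A$ contains no prime, then $n\notin\mathbb P+\mathcal B$. This proves the lower bound for $E(x)$.

If $B(x)/\log x$ does not tend to infinity, the bound applies with a fixed $\lambda$ along an unbounded sequence of $x$. Then $E(x)\ne o(x)$, which proves the conjecture.

For the last assertion, take $\lambda=\min(c,\theta/(2C))\log\log x$. If $B(x)\le\lambda L$, then $E(x)\ge x\exp(-L^{\theta/2})$. For large $x$ this contradicts the hypothesis. ∎

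**Proof of Corollary 3.** Take $x=q$ and
$$A=\{jq:\ 0\le j\le\lambda\varphi(q)(\log q)/q\}.$$
Since $\varphi(q)(\log q)/q\to\infty$, we have $|A|\le2\lambda\frac{\varphi(q)}q\log q$. Also $A\subset[0,q^2]$. If $1\le n\le q$, $(n,q)=1$ and $n+A$ contains no prime, then $p(q,n)>\lambda\varphi(q)\log q$. Now apply Theorem 2 with $2\lambda$ in place of $\lambda$. ∎

## 6. Intervals with a prescribed number of primes

We first show that almost every $n$ has a prime-free translate among boundedly many disjoint candidates.

**Proposition 9.** *For $\lambda\ge1$ and $\varepsilon>0$ there is an integer $T$ such that the following holds for all large $x$. Let $A^1,\dots,A^T\subset[-x^2,x^2]$ be pairwise disjoint sets, each of at most $\lambda\log x$ integers. Then, for all but $\varepsilon x$ integers $1\le n\le x$, at least one of the sets $n+A^t$ contains no prime.*

*Proof.* Choose $u\ge u_0$ with $c_1\log u\ge48\lambda/\varepsilon$ and $12e^{-u}+2/u\le\varepsilon/4$. Then choose $T\ge32e^{u^3}/\varepsilon$. Take $q=1$ and $\mathcal H=\bigcup_tA^t$.

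By (2), all but $\varepsilon W/4$ classes $b$ satisfy
$$\sum_t|A_b^t|\le\frac{24\lambda TL}{\varepsilon\log L}.$$
For such a class, at least $T/2$ of the sets $A_b^t$ are small. Let $\bar w$ be the mean of their weights. Parts 1–3 of Proposition 8 give
$$\langle(\bar w-1)^2\rangle_b\le2e^{u^3}/T+3e^{-u}.$$

Let $\mathcal E$ be the set of $n$ for which every $n+A^t$ contains a prime exceeding $R$. Such a prime is coprime to $W$, so part 4 gives $\langle\bar w\mathbf 1_{\mathcal E}\rangle_b\le1/u$. Separating the cases $\bar w<1/2$ and $\bar w\ge1/2$, we get
$$\langle\mathbf 1_{\mathcal E}\rangle_b\le4\langle(\bar w-1)^2\rangle_b+2/u\le\varepsilon/2.$$

Hence $\mathcal E$ contains at most $(3\varepsilon/4+o(1))x$ integers up to $x$. Finally, at most $L^2R=o(x)$ integers $n$ have a prime $\le R$ in $n+\mathcal H$. ∎

We use two published results.

**(M)** [Mas] For each $m\ge0$ there is $\lambda_m>0$ with the following property. For fixed $0<\lambda<\lambda_m$ and all large $x$, there are $\gg_{m,\lambda}x$ integers $n\le x$ with $|[n,n+\lambda\log n]\cap\mathbb P|=m$.

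**(S)** [HR, Theorem 3.11] Uniformly for $h\ge1$, we have $\#\{p\le x:p+h\in\mathbb P\}\ll\frac h{\varphi(h)}\frac x{L^2}$.

The final sliding argument follows the idea of [Fr, Mas].

**Proof of Theorem 4.** For $m=0$, apply Theorem 2 to $A=\{1,\dots,\lfloor\lambda L\rfloor\}$.

Let $m\ge1$, and put $f(n)=\pi(n+\lambda\log n)-\pi(n)$. The right endpoint of the interval increases with $n$, so
$$f(n+1)\ge f(n)-\mathbf 1_{\mathbb P}(n+1).\tag{14}$$

Apply (M) with $m+1$ and a parameter less than $\min(\lambda,\lambda_{m+1})$, and discard prime values of $n$. We obtain $\alpha>0$ such that, for all large $x$, at least $\alpha x$ integers $n\le x$ have $f(n)\ge m+1$.

Let $\ell=\lceil\lambda L\rceil$. Apply Proposition 9, with parameters $\lambda+1$ and $\alpha/4$, to the sets $A^t=\{t\ell+1,\dots,t\ell+\ell\}$. For all but $\alpha x/4$ integers $n\le x-T\ell$, there is $1\le t\le T$ with $f(n+t\ell)=0$.

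For a fixed $\eta>0$, call a prime $p\le x$ *crowded* if $(p,p+\eta L]$ contains a prime. By (S) and the bound $\sum_{h\le t}h/\varphi(h)\ll t$, there are $O(\eta x/L)$ crowded primes. Choose $\eta$ so small, in terms of $\alpha,T,\lambda$, that at most $\alpha x/4$ of the intervals $(n,n+T\ell]$ contain one.

At least $\alpha x/3$ integers $n\le x-T\ell$ now have all of the following properties:

- $f(n)\ge m+1$;
- $f(n_0)=0$ for some $n_0\in(n,n+T\ell]$;
- the interval $(n,n+T\ell]$ contains no crowded prime.

For such an $n$, let $n_1$ be the largest integer in $[n,n_0)$ with $f(n_1)\ge m+1$. Then $f\le m$ on $(n_1,n_0]$. By (14), $p=n_1+1$ is prime and $f(p)=m$.

As $p$ is not crowded, (14) gives $f\ge m\ge1$ on the integers of $[p,p+\eta L]$. Therefore $n_0>p+\eta L$, and $f=m$ on all these integers.

So $(n,n+T\ell]$ contains at least $\eta L$ integers $n'$ with $f(n')=m$. Each $n'$ arises from at most $T\ell$ values of $n$. The number of $n'\le x$ with $f(n')=m$ is thus at least $\alpha\eta Lx/(3T\ell)\gg_{m,\lambda}x$. ∎

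## 7. Chains of large gaps

We use the Bombieri–Vinogradov theorem with the exceptional modulus removed; see [FGKMT, proof of Lemma 7.2].

**(BV)** There is an absolute $c_2>0$ such that, for each large $x$, some prime $p_*\le x$ satisfies
$$\sum_{\substack{d\le x^{1/3}\\p_*\nmid d}}\max_{(a,d)=1}\Big|\pi(x;d,a)-\frac{\operatorname{li}x}{\varphi(d)}\Big|\ll xe^{-c_2\sqrt L}.$$

In this section $p_*$ is this prime, $q=1$, $\mathcal H\subset[1,L^2]$, and $u$ is fixed as $x\to\infty$. Let $\mathbb P'$ be the set of primes exceeding $D$.

**Lemma 10.** *Let $A$ be small, $h\in\mathcal H\setminus A$ and $(b+h,W)=1$. If $x$ is large in terms of $u$, then*
$$\langle w_A(n)\mathbf 1_{\mathbb P'}(n+h)\rangle_b\ge\frac{2W}{3\varphi(W)L}.$$

*Proof.* Let $\Delta(d)$ be $D$ plus the maximum appearing in (BV). The number of $n\le x$ with $n+h$ in $\mathbb P'$ and in a given reduced class modulo $d$ is $\operatorname{li}x/\varphi(d)+O(\Delta(d))$. By Cauchy–Schwarz and the trivial bound $\Delta(d)\ll x/\varphi(d)$,
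$$\sum_{d\le x^{1/3},\ p_*\nmid d}\mu^2(d)(2u^2)^{\omega(d)}\Delta(d)\ll_u xL^{O_u(1)}e^{-c_2\sqrt L/2}.\tag{15}$$

Let $\mathfrak m$ be a non-colliding monomial of $w_A$, with $j$ and $d_1$ as in the proof of Lemma 7. Here $j\le2u^2$ and $d_1\le D^2$. A good prime that divides $n+a$ for some $a\in A$ cannot divide $n+h$. So all the classes that arise for $n+h$ are reduced.

Apply (F) with $\mathcal X=\operatorname{li}x/\varphi(Wd_1)$, $g(p)=j/(p-1)$, and $\kappa,K_0,s$ as before. Since $\omega(d_1)\le u^4$ and good primes exceed $L^6$,
$$\frac1{\varphi(d_1)}\prod_{p\in\mathcal P_0}\Big(1-\frac j{p-1}\Big)=(1+o(1))\,\mathbf E\mathfrak m.$$
Therefore, for large $x$,
$$\sum_{\substack{n\in\mathcal N_b\\n+h\in\mathbb P'}}\mathfrak m(n)=\frac{\operatorname{li}x}{\varphi(W)}\big(1+O(e^{-u^4/20})\big)\mathbf E\mathfrak m+O\Big(\sum_{d_0\le x^{1/10}}(2u^2)^{\omega(d_0)}\Delta(Wd_0d_1)\Big),$$
where $d_0$ runs over squarefree products of primes of $\mathcal P_0$.

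The monomial $\mathfrak m$ involves $O_u(1)$ variables. Its coefficient in $w_A^*$ is at most the value of $\Gamma_A^2$ at the point where exactly these variables equal $1$. That value is $O_u(1)$. For a given $d_1$ there are $L^{O_u(1)}$ monomials.

The modulus $Wd_0d_1\le x^{1/3}$ is squarefree, is coprime to $p_*$, and determines $d_0$ and $d_1$. By (15) and $W\le4^{L^{1/3}}$, the remainders total $o(x/(WL))$.

The colliding monomials are handled by (7). As $\mathbf Ew_A=1$ and $\mathbf Ew_A^*\le e^{u^3}$, we conclude that
$$\sum_{\substack{n\in\mathcal N_b\\n+h\in\mathbb P'}}w_A(n)=\frac{\operatorname{li}x}{\varphi(W)}\big(1+O(e^{-u})\big).$$
Divide by $|\mathcal N_b|\sim x/W$. ∎

**Proof of Theorem 5.** We suppress the primes outside a row of narrow windows. We shall choose $\eta\in(0,1/2]$ and an integer $T$ in terms of $k$ only. Put $\ell=\lceil(\lambda+1)L\rceil$ and $\mathcal H=\{1,\dots,T\ell\}$. Let $\Omega$ be the union of the *windows*
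$$\{t\ell+1,\dots,t\ell+\lfloor\eta L\rfloor\},\qquad0\le t<T,$$
and put $A=\mathcal H\setminus\Omega$.

By Selberg's upper bound sieve [HR, Chapter 3], an interval of length $Q\ge L^{2/3}$ contains $O(Q/\log L)$ integers coprime to $W$. So for every $b$, each window contains $O(\eta L/\log L)$ elements of $\Omega_b$. For the same reason, we can fix $u\ge\max(u_0,T)$, depending on $T$ and $\lambda$, such that $A_b$ and $\Omega_b$ are small for every $b$.

For $n\in\mathcal N_b$ put $w(n)=w_{A_b}(n)$, and write $\langle\cdot\rangle=W^{-1}\sum_b\langle\cdot\rangle_b$. Let $Z(n)$ be the number of $h\in\Omega$ with $n+h\in\mathbb P'$. Let $Y(n)$ be the number of pairs $h<h'$ of such shifts lying in the same window.

*The first moment.* By Lemma 10 and the identity in (2),
$$\langle wZ\rangle\ge\frac{2|\Omega|}{3L}\ge\frac{T\eta}2.\tag{16}$$

*Close pairs.* For $h\in\Omega_b$ define
$$\nu_h=I_h\Big(\frac1{G(D)}\sum_{r\le D}\xi_{r,h}\Big)^2.$$
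This is nonnegative, and it equals $1$ when $n+h\in\mathbb P'$. So on $\mathcal N_b$ we have
$$wY\le F:=w_{A_b}\sum\nu_h\nu_{h'},$$
where the sum is over pairs $h<h'$ of $\Omega_b$ in the same window.

We have $\|\nu_h\|\le D^4$ and $\nu_h^*\le I_hM_h^2$. Hence $\deg F\le2u^2+2$, $\|F\|\le L^4D^{12}$ and $F^*\le\Gamma_{A_b}^2\Gamma_{\Omega_b}^2$. By (10), $F$ is tame.

Given $I$, the variables $w_{A_b},\nu_h,\nu_{h'}$ are independent, and $\mathbf E(\nu_h\mid I)=I_h/G(D)$. By (11), (6), (3) and Lemma 6,
$$\mathbf E(w_{A_b}\nu_h\nu_{h'})\le\frac{V^2}{G(D)^2}\ll\Big(\frac{\log L}L\Big)^2.$$
There are $O(T(\eta L/\log L)^2)$ pairs, so Lemma 7 gives
$$\langle wY\rangle\le C_2T\eta^2+e^{-u}.\tag{17}$$
The constant $C_2$ is absolute. In particular it does not depend on $u$, $T$ or $\eta$.

*Conclusion.* Choose $\eta=\min(1/2,\,1/(4kC_2))$ and $T\ge(8k+8)/\eta$. By (16), (17) and part 1 of Proposition 8,
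$$\langle w\,(Z-kY-k)\rangle\ge T\eta/4-2k\ge2.$$

A window containing $j$ primes contributes $j-k\binom j2\le1$ to $Z-kY$. So $Z-kY-k\le T$ pointwise. By part 4 of Proposition 8, the integers in the sets $\mathcal N_b\cap\mathcal R_{A_b}$ contribute at most $T/u\le1$ to the last average.

Let $\mathcal G$ be the set of the remaining $n\le x$ that satisfy $Z>k(Y+1)$. Then $\langle w\mathbf 1_{\mathcal G}\rangle\ge1/T$. Cauchy–Schwarz and part 2 give $\langle\mathbf 1_{\mathcal G}\rangle\ge T^{-2}e^{-u^3}$, and so $|\mathcal G|\gg_{k,\lambda}x$.

Take $n\in\mathcal G$ with $D<n\le x-T\ell$. The set $n+A$ contains no prime. So the primes in $(n,n+T\ell]$ are exactly the $Z$ primes in $n+\Omega$. At most $Y$ of the gaps between consecutive ones lie inside a window, and all the other gaps exceed $\lambda L$.

Cutting at the gaps inside windows leaves at most $Y+1$ runs of consecutive primes. Since $Z>k(Y+1)$, some run has at least $k+1$ primes. Its first prime $p\le x$ begins $k$ consecutive gaps, each exceeding $\lambda L\ge\lambda\log p$.

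Each such $p$ arises from at most $T\ell$ values of $n$. Hence, for every large $x$, there are $\gg_{k,\lambda}x/L$ such primes $p\le x$. The theorem follows from $\pi(x)\ll x/L$. ∎
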